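\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Qell}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\IW}{\mathcal{IW}}
\newcommand{\Spr}{\widetilde{\mathcal{N}}}
\newcommand{\dg}{\check{\mathfrak{g}}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\av}{\mathsf{av}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\asph}{\mathsf{asph}}
\newcommand{\Wfin}{W_{\mathrm{fin}}}
\newcommand{\Z}{\mathrm{Z}}
\newcommand{\isoto}{\overset{\sim}{\longrightarrow}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
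\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thrm]{Remark}

\title[Central sheaves in mixed and equal characteristic]{Central sheaves in mixed and equal characteristic and weight-monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a split reductive group over a $p$-adic field, we prove that the central functor defined by $p$-adic nearby cycles agrees with Gaitsgory's central functor under the equivalence of affine Hecke categories in mixed and equal characteristic. This answers a question of Ansch\"utz-Louren\c{c}o-Wu-Yu. We deduce the weight-monodromy property of $p$-adic central sheaves for all coweights, and the $p$-adic Arkhipov-Bezrukavnikov equivalence in the remaining types $G_2$, $F_4$ and $E_8$. The proof is a rigidity theorem for central functors, obtained from the tilting property and the regular quotient.
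\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Gaitsgory's central functor \cite{Gai01} attaches to a representation of the Langlands dual group $\check G$ a perverse sheaf on the affine flag variety of a split reductive group $G$ over a Laurent series field. It is defined by nearby cycles, and it lifts Bernstein's description of the center of the Iwahori-Hecke algebra. The equivalences of Arkhipov-Bezrukavnikov \cite{AB} and Bezrukavnikov \cite{Bez} are built from it.

Over a $p$-adic field there are two candidates for such a functor. The first is given by nearby cycles on the $p$-adic Hecke stack \cite{AGLR}, \cite{ALWY}. It starts from the Satake equivalence of Fargues-Scholze \cite{FS}, and it governs the cohomology of local models. The second is obtained by transporting Gaitsgory's functor along an equivalence between the affine Hecke categories in mixed and equal characteristic. Such equivalences are due to Bando \cite{Ban} and Yun-Zhu \cite{YZ}; see \cite{BC} for a motivic version. This is the route by which Bezrukavnikov's equivalence reaches $p$-adic groups, and hence Zhu's categorical local Langlands correspondence \cite{Zhu}.

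The problem of comparing the two functors is posed in the introduction of \cite{ALWY}. We solve it here. We also settle two questions which that paper leaves open because neither Gabber's theorem nor loop rotation is available for $p$-adic nearby cycles.

\subsection{Main result}
Let $F$ be a finite extension of $\mathbb{Q}_p$ with residue field $\mathbb{F}_q$, and put $F^\flat=\mathbb{F}_q(\!(t)\!)$. Let $G$ be a split connected reductive group. Denote by $\cH$ and $\cH^\flat$ the Iwahori-equivariant derived categories of $\Qell$-sheaves, $\ell\neq p$, on the affine flag varieties of $G_F$ and $G_{F^\flat}$. Nearby cycles give monoidal functors
$$\Z:\Rep(\check G)\rightarrow\cH,\qquad \Z^\flat:\Rep(\check G)\rightarrow\cH^\flat.$$
Each carries a Frobenius structure, a monodromy operator ($N$, resp. $N^\flat$), and \textit{half-braidings} $\Z(V)\star X\cong X\star\Z(V)$. The operator $N^\flat$ is a sum of operators $N^{\flat,i}$ indexed by the simple factors of $\check G$.

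A \textit{comparison equivalence} is a Frobenius-equivariant monoidal equivalence $\Phi:\cH\rightarrow\cH^\flat$ which matches standard and costandard objects. The equivalence of \cite{YZ} is an example. One can \textit{twist} $\Phi$, by rescaling its monoidal and Frobenius constraints by a bicharacter and a character of $\pi_1(G)$. This does not change the underlying functor.

\begin{thrm}\label{intro:main}
Let $\Phi$ be any comparison equivalence. After twisting $\Phi$, there is an isomorphism of monoidal functors
$$\eta:\Phi\circ\Z\isoto\Z^\flat$$
such that
\begin{enumerate}
\item $\eta$ is compatible with Frobenius;
\item $\eta$ identifies the half-braidings against every perverse sheaf;
\item $\eta$ carries $N$ to $\sum_i c_iN^{\flat,i}$, for some non-zero scalars $c_i$.
\end{enumerate}
It is unique up to the center of $\check G$.
\end{thrm}

Twists of comparison equivalences are comparison equivalences, so the twist cannot be avoided in a statement about an arbitrary $\Phi$. There is nothing to twist when $G$ is simply connected.

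\subsection{Strategy of the proof}
The functor $\Phi$ is not known to interact with nearby cycles in any way. We therefore forget where $\Phi\circ\Z$ came from, and prove that its formal properties determine it.

\begin{thrm}\label{intro:rigid}
Up to twist, $\Z^\flat$ is the only central functor to $\cH^\flat$ in the sense of Definition~\ref{def:central}.
\end{thrm}

The method comes from \c{C}ilo\u{g}lu's work on ramified groups \cite{Cil}. There, a geometric construction of the desired central functor is missing. It is replaced by two facts: the Iwahori-Whittaker averages of enough central sheaves are tilting, and the projection to the \textit{regular quotient} is fully faithful on tilting objects. The second fact goes back to \cite{BBM} and \cite{BRR}. In our situation the missing object is a geometric comparison of two families of nearby cycles, and we replace it in the same way. There are three steps.
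\begin{itemize}
\item[Step 1:] The projection to the regular quotient is fully faithful on central sheaves themselves, before averaging (Proposition~\ref{prop:ff}). The averages of $\Phi\Z(V)$ and $\Z^\flat(V)$ are tilting by a theorem of Bezrukavnikov and Morton-Ferguson \cite{BMF}, and they have the same class. So they are isomorphic, and the isomorphism lifts to $\cH^\flat$.
\item[Step 2:] These isomorphisms are far from unique. Frobenius weights remove the ambiguity, and they force the monoidal structures and the half-braidings to agree.
\item[Step 3:] Weights also force $N=\sum c_iN^{\flat,i}$. Constant terms reduce the non-vanishing of the $c_i$ to semisimple rank one. The use of Levi subgroups for this purpose is borrowed from \cite{BRR}; it is mentioned as a possibility in \cite{ALWY}.
\end{itemize}

\subsection{Other results}
The first consequence is the analogue of Gabber's theorem.

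\begin{thrm}\label{intro:wm}
Let $G$ be an unramified reductive group over $F$, let $\G$ be a parahoric model, and let $\mu$ be any dominant coweight. The weight filtration on the nearby cycles $\Z_\G(V_\mu)$ of the intersection complex of $\Gr_{G,\leq\mu}$ agrees with the monodromy filtration.
\end{thrm}

For minuscule $\mu$ this was deduced in \cite{ALWY} from the local weight-monodromy theorem of Hansen-Zavyalov \cite{HZ}. For other $\mu$ the local model is not representable by a scheme, and that argument does not apply.

The second consequence concerns the functor $\cF_\IW$ of \cite{ALWY}, from equivariant coherent sheaves on the Springer resolution to $p$-adic Iwahori-Whittaker sheaves.

\begin{thrm}\label{intro:ab}
For every split $G$ over $F$, the Iwahori-Whittaker average of every $\Z(V)$ is tilting, and
$$\cF_\IW:D^{\mathrm b}\Coh^{\check G}(\Spr)\rightarrow D_\IW$$
is an equivalence.
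\end{thrm}

This is proven in \cite[Theorems 1.3 and 1.5]{ALWY} for classical groups and types $E_6$, $E_7$, and it is conjectured there in general. The coherent descriptions in \cite{Ban} and \cite{YZ} hold in all types, but they are obtained by transport and do not involve $\Z$ or $\cF_\IW$.

We do not treat ramified groups or torsion coefficients. All compatibilities are stated in homotopy categories, and we make no claim about higher coherences.

\subsection{Contents}
Sections~\ref{sec:hecke} and~\ref{sec:central} fix notation and state the results we import. Section~\ref{sec:regular} carries out Step 1, and Section~\ref{sec:rigid} carries out Step 2. In Section~\ref{sec:monodromy} we compare the monodromy operators and prove Theorems~\ref{intro:main} and~\ref{intro:wm}. Section~\ref{sec:proof} proves Theorem~\ref{intro:ab}.

\section{Affine Hecke categories}\label{sec:hecke}
Apart from Section~\ref{subsec:comparison}, everything here applies to both $F$ and $F^\flat$. We add the superscript $\flat$ only when the two have to be distinguished.

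\subsection{Sheaves on the affine flag variety}\label{subsec:sheaves}
Fix a pinning of $G$ with maximal torus $T$, and let $\I$ be the corresponding Iwahori model. Let $\Fl$ be its affine flag variety over $\overline{\mathbb{F}}_q$; for $F$ this is the Witt vector version. Let $\cH$ be the bounded constructible derived category of $\mathrm{L}^+\I$-equivariant $\Qell$-sheaves on $\Fl$. It is monoidal for the convolution product $\star$, with unit $\delta$. Let $\cP\subset\cH$ be the perverse heart.

The Iwahori-Weyl group is $W=X_*(T)\rtimes\Wfin=W_{\mathrm{aff}}\rtimes\Omega$. The group $\Omega=\pi_1(G)$ of length zero elements is also the character group of the center of $\check G$. It indexes the components of $\Fl$, and gives a grading $\cH=\bigoplus_{\omega\in\Omega}\cH_\omega$ compatible with $\star$. For $w\in W$ we have the standard, costandard and simple perverse sheaves $\Delta_w$, $\nabla_w$, $\IC_w$. For $\lambda\in X_*(T)$ we have the translation $t_\lambda\in W$ and the Wakimoto sheaf $J_\lambda\in\cP$. We use the following standard facts, for which see \cite{AB}, \cite[Chapter 4]{AR} and \cite{ALWY}.
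\begin{enumerate}
\item The object $\Delta_w$ is invertible, and $\Delta_x\star\Delta_y\cong\Delta_{xy}$ if $\ell(xy)=\ell(x)+\ell(y)$.
\item For a simple reflection $s$, there is an exact sequence $0\to\delta\to\Delta_s\to\IC_s\to0$.
\item If $sw<w$, then every composition factor $\IC_y$ of a perverse cohomology sheaf of $\IC_w\star X$, $X\in\cH$, satisfies $sy<y$. Indeed, $\IC_w\star X$ is equivariant for the minimal parahoric attached to $s$.
\item The object $J_\lambda$ is invertible, $[J_\lambda]=[\Delta_{t_\lambda}]$ in $K_0(\cP)$, and $J_\lambda\cong\nabla_{t_\lambda}$ for dominant $\lambda$.
\end{enumerate}
An object $A\in\cP$ is \textit{convolution exact} if $A\star X$ and $X\star A$ are perverse for all $X\in\cP$.

\subsection{Weil sheaves}
Let $\phi$ be the monoidal autoequivalence of $\cH$ given by Frobenius pullback. A \textit{Weil structure} on $X$ is an isomorphism $\varphi_X:\phi X\to X$. We write $X^{(a)}$ for $X$ with the Weil structure $a\varphi_X$, where $a\in\Qell^\times$. For Weil objects $X,X'$, Frobenius acts on $\Hom(X,X')$ by
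$$\Fr(f)=\varphi_{X'}\circ\phi(f)\circ\varphi_X^{-1}.$$
The fixed elements are the \textit{Weil morphisms}. Unadorned $\Hom$ always means all morphisms in $\cH$.

Fix $q^{1/2}\in\Qell$. We give $\Delta_w,\nabla_w,\IC_w$ the Weil structures extending $\Qell[\ell(w)](\ell(w)/2)$ on the cell of $w$. The simple Weil perverse sheaves are the $\IC_w^{(a)}$. A Weil perverse sheaf is \textit{mixed} if the scalars $a$ in its composition factors are $\ell$-adic units and Weil numbers. Such a sheaf has a weight filtration, whose $i$-th step is the largest Weil subobject with composition factors of weight $\leq i$. The graded pieces are semisimple in $\cP$ \cite[5.3.5, 5.3.8]{BBD}.

Let $X$ be mixed, and let $N\in\End(X)$ satisfy $\Fr(N)=q^{-1}N$. We call $(X,N)$ \textit{monodromy-pure} if $N^i:\gr_iX\to\gr_{-i}X$ is an isomorphism for all $i\geq0$. This says that the weight filtration is the monodromy filtration. It implies that $\ker N$ has weights $\leq0$.

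\subsection{Iwahori-Whittaker averaging}\label{subsec:iw}
Let $D_\IW$ be the category of Iwahori-Whittaker sheaves on $\Fl$; see \cite{AB} for $F^\flat$ and \cite[\S6]{ALWY} for $F$. Its heart $\cP_\IW$ is a highest weight category, with standard and costandard objects $\Delta^\IW_\lambda$, $\nabla^\IW_\lambda$ indexed by $X_*(T)$. The space $\Hom(\Delta^\IW_\lambda,\nabla^\IW_\mu[n])$ is a line if $\lambda=\mu$ and $n=0$, and vanishes otherwise.

The averaging functor $\av=\Delta^\IW_0\star(-):\cH\to D_\IW$ is t-exact. For $w\in\Wfin t_\lambda$ it sends $\Delta_w$ to $\Delta^\IW_\lambda$ and $\nabla_w$ to $\nabla^\IW_\lambda$. It kills $\IC_w$ when $w$ is not minimal in $\Wfin w$. So it factors through the \textit{aspherical quotient} $\cP_\asph$ of $\cP$ by these objects. The \textit{regular quotient} is the further Serre quotient by all $\IC_w$ with $\ell(w)>0$.

\subsection{Comparison equivalences}\label{subsec:comparison}
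\begin{defn}
A \textit{comparison equivalence} is a $\Qell$-linear triangulated monoidal equivalence $\Phi:\cH\to\cH^\flat$, together with a monoidal isomorphism $\Phi\phi\cong\phi\Phi$, such that $\Phi(\Delta_w)\cong\Delta_w$ and $\Phi(\nabla_w)\cong\nabla_w$ for all $w\in W$.
\end{defn}

Comparison equivalences exist by \cite[Theorem 1.1]{YZ}: restrict the equivalence there to the subcategories generated by the standard objects, and extend scalars from $\mathbb{Z}_\ell$ to $\Qell$. Every comparison equivalence is t-exact and preserves each $\IC_w$, because the two halves of the t-structure are generated by shifts of standard and of costandard objects.

For a bicharacter $c$ of $\Omega$, let $T_c$ be the identity functor of $\cH^\flat$ with the monoidal constraint $c(\omega,\omega')$ on $\cH^\flat_\omega\times\cH^\flat_{\omega'}$. The \textit{twist} of $\Phi$ by $c$ is $T_c\circ\Phi$. The twist by a character $\chi$ of $\Omega$ multiplies the isomorphism $\Phi\phi\cong\phi\Phi$ by $\chi(\omega)$ on $\cH_\omega$.

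\begin{lem}\label{lem:normalize}
After twisting by a character, $\Phi(\IC_w)\cong\IC_w$ as Weil sheaves for all $w$. In particular, $\Phi$ then preserves mixedness and weight filtrations.
\end{lem}
\begin{proof}
Since $\End(\Delta_w)=\Qell$, we have $\Phi(\Delta_w)\cong\Delta_w^{(a_w)}$ for some scalar $a_w$, and then $\Phi(\IC_w)\cong\IC_w^{(a_w)}$. By monoidality, $a_{xy}=a_xa_y$ when the lengths add. For a simple reflection $s$, the isomorphism ${}^pH^{-1}(\IC_s\star\IC_s)\cong\IC_s(1/2)$ gives $a_s^2=a_s$, so $a_s=1$. Thus $a$ factors through a character of $\Omega$, and a twist removes it.
\end{proof}

From now on, $\Phi$ is normalized in this way.

\section{Central functors}\label{sec:central}
We isolate the properties shared by $\Z$ and $\Z^\flat$, and then list the results which are so far known only in equal characteristic.

\subsection{Definition}
For dominant $\lambda$, let $V_\lambda$ be the irreducible representation of highest weight $\lambda$. Let $w_\lambda\in W$ be the element whose cell maps isomorphically onto the open Iwahori orbit of the Schubert variety $\Gr_{\leq\lambda}$ in the affine Grassmannian.

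\begin{defn}\label{def:central}
A \textit{central functor} is a $\Qell$-linear monoidal functor $Y:\Rep(\check G)\to\cH$ with the following properties and structure.
\begin{itemize}
\item[(C1)] Each $Y(V)$ is perverse and convolution exact.
\item[(C2)] There are isomorphisms $\tau_{V,X}:Y(V)\star X\to X\star Y(V)$, natural and multiplicative in each of $V$ and $X\in\cH$. The map $\tau_{V,Y(V')}$ is the image of the flip $V\otimes V'\to V'\otimes V$.
\item[(C3)] The $Y(V)$ have Weil structures. The maps $Y(f)$, the monoidal constraints, and the $\tau_{V,X}$ for Weil objects $X$ are Weil morphisms.
\item[(C4)] In $K_0(\cP)$ we have $[Y(V)]=\sum_\mu\dim V(\mu)\,[\Delta_{t_\mu}]$, where $V(\mu)$ is the weight space. The sheaf $\IC_{w_\lambda}$ occurs exactly once in $Y(V_\lambda)$, and it occurs with its normalized Weil structure.
\end{itemize}
\end{defn}

\subsection{Nearby cycles}
Normalize the Satake sheaves to have weight zero, fix a lift of geometric Frobenius, and fix a generator of $\mathbb{Z}_\ell(1)$.

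\begin{thrm}[Gaitsgory; Ansch\"utz, Gleason, Louren\c{c}o, Richarz, Wu, Yu]\label{thm:nearby}
For both $F$ and $F^\flat$, the nearby cycles of the Satake sheaves form a central functor $\Z$. Inertia acts unipotently on $\Z(V)$. Its logarithm $N_V$ is natural in $V$ and satisfies
$$N_{V\otimes V'}=N_V\star\id+\id\star N_{V'},\qquad\Fr(N_V)=q^{-1}N_V.$$
\end{thrm}
\begin{proof}
Properties (C1) and (C2), unipotence, and the existence of a Wakimoto filtration with graded pieces $J_\mu\otimes V(\mu)$ are proven in \cite{Gai01}, \cite{Gai04}, \cite{AB} for $F^\flat$, and in \cite[Theorem 1.1]{ALWY}, building on \cite{AGLR}, for $F$. We use the usual symmetry of $\Rep(\check G)$, so the half-braiding includes the sign which corrects the fusion constraint.

The monoidal constraints and the half-braidings are constructed from correspondences defined over the ring of integers. Hence they commute with the Weil group. This gives (C3) and the formulas for $N$.

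The Wakimoto filtration gives the class in (C4). In particular, the support of $\Z(V_\lambda)$ has dimension $\ell(t_\lambda)=\ell(w_\lambda)$. So the cell of $w_\lambda$ is the only cell of the support which can lie over the open Iwahori orbit of $\Gr_{\leq\lambda}$. The pushforward of $\Z(V_\lambda)$ to the affine Grassmannian is the nearby cycles sheaf at hyperspecial level, which is the normalized intersection complex of $\Gr_{\leq\lambda}$. Restricting to that orbit gives the rest of (C4).
\end{proof}

By Lemma~\ref{lem:normalize}, $\Phi\circ\Z$ is a central functor to $\cH^\flat$.

\subsection{Coherent functor}\label{subsec:coherent}
Let $\Spr\to\cN\subset\dg$ be the Springer resolution for $\check G$, and let $\cO$ be the structure sheaf of $\Spr$. Since $\Gamma(\Spr,\cO)=\cO(\cN)$, the equivariant morphisms $V\otimes\cO\to V'\otimes\cO$ form the space
$$M(V,V')=\{\text{$\check G$-equivariant maps }\cN\to\Hom(V,V')\}.$$
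It is finite dimensional and graded by polynomial degree, and $M(V,V')_0=\Hom_{\check G}(V,V')$. The \textit{tautological endomorphism} of $V\otimes\cO$ is the degree one element which sends $x\in\cN$ to its action $x_V$ on $V$.

For both fields there is a monoidal functor
$$\cF:D^{\mathrm b}\Coh^{\check G}(\Spr)\to\cH,$$
see \cite{AB}, \cite[Chapter 6]{AR} and \cite[Theorem 1.2]{ALWY}. It restricts to $\Z$ along $V\mapsto V\otimes\cO$. It sends $\cO(\lambda)$ to $J_\lambda$, and the tautological endomorphism of $V\otimes\cO$ to $N_V$. We put $\cF_\IW=\av\circ\cF$.

\begin{lem}\label{lem:generate}
Every element of $M(V,V')_d$ is obtained by composition and tensor product from morphisms of $\Rep(\check G)$ and exactly $d$ tautological endomorphisms.
\end{lem}
\begin{proof}
Let $\nu:\cO\to\dg\otimes\cO$ be the inclusion of $\cN$ in $\dg$. The map $(\dg^*)^{\otimes d}\to\cO(\cN)_d$ is surjective. By complete reducibility, an element of degree $d$ is therefore the composite of $\id_V\otimes\nu^{\otimes d}$ with a morphism $V\otimes\dg^{\otimes d}\to V'$. Choose a faithful representation $U$ and an equivariant retraction $U\otimes U^*\to\dg$. Then $\nu$ is the composite of the coevaluation, the tautological endomorphism on the factor $U$, and this retraction.
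\end{proof}

\subsection{Results in equal characteristic}
\begin{thrm}\label{thm:equal}
The following hold for $F^\flat$.
\begin{enumerate}
\item \textup{(Gabber)} For all $V$ and $w$, the pair $(\Z^\flat(V)\star\IC_w,\,N^\flat_V\star\id)$ is mixed and monodromy-pure.
\item Every morphism $\IC_x\to\Z^\flat(V)\star\IC_w$ is killed by $N^\flat_V\star\id$.
\item \textup{(Arkhipov-Bezrukavnikov)} The functor $\cF^\flat_\IW$ is an equivalence, and $\av$ induces an equivalence $\cP^\flat_\asph\cong\cP^\flat_\IW$.
\item \textup{(Bezrukavnikov, Morton-Ferguson)} If $A\in\cP^\flat$ is convolution exact, then $\av(A)$ is tilting.
\end{enumerate}
\end{thrm}
\begin{proof}
By \cite{Gai01}, the pair in (1) consists of the nearby cycles of a pure perverse sheaf of weight zero and their monodromy. So \cite[\S5.1]{BB} applies. For (2), the monodromy of loop rotation is an endomorphism of the identity functor of $\cP^\flat$. It vanishes on simple objects, and on these nearby cycles it equals $N^\flat_V\star\id$ up to sign; see \cite{AB} and \cite[\S9.3]{AR}. Part (3) is \cite[Theorems 1 and 2]{AB}. Part (4) is the conjecture of Arkhipov-Bezrukavnikov proven in \cite{BMF}.
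\end{proof}

\section{Regular quotient and tilting objects}\label{sec:regular}
In this section we show that the values of a central functor to $\cH^\flat$ are determined as Weil sheaves.

\subsection{Projection of central sheaves to the regular quotient}
The next proposition holds for both fields. It is the counterpart, before averaging, of the full faithfulness on tilting objects used in \cite[\S6]{Cil}.

\begin{prop}\label{prop:ff}
Let $Y,Y'$ be monoidal functors satisfying \textup{(C1)}. Let $\mathcal{K}\subset\cP$ be a Serre subcategory containing no $\IC_w$ with $\ell(w)=0$. Then
$$\Hom_\cP(Y(V),Y'(V'))\rightarrow\Hom_{\cP/\mathcal{K}}(Y(V),Y'(V'))$$
is bijective for all $V,V'$. In particular, this holds for the regular and the aspherical quotient.
\end{prop}
\begin{proof}
Let $\ell(w)>0$, and choose a simple reflection $s$ with $sw<w$. The object $B=\IC_w\star Y(V^*)$ is perverse by (C1). Its composition factors $\IC_y$ satisfy $sy<y$, so none of them is $\delta$. Since $Y$ is monoidal, $Y(V^*)$ is both a left and a right dual of $Y(V)$. Therefore
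$$\Hom(\IC_w,Y(V))\cong\Hom(B,\delta)=0,\qquad\Hom(Y(V),\IC_w)\cong\Hom(\delta,B)=0.$$
The same holds for $Y'$. Thus $Y(V)$ has no non-zero quotient in $\mathcal{K}$, and $Y'(V')$ has no non-zero subobject in $\mathcal{K}$. The claim now follows from the definition of morphisms in a Serre quotient.
\end{proof}

\subsection{Morphisms between central sheaves}
\begin{cor}\label{cor:hom}
The functor $\cF^\flat$ induces isomorphisms
$$M(V,V')\isoto\Hom(\Z^\flat(V),\Z^\flat(V')),$$
compatible with composition and tensor product. Frobenius acts on the image of $M(V,V')_d$ by $q^{-d}$. In particular, $\Z^\flat$ is fully faithful as a functor to Weil sheaves and Weil morphisms.
\end{cor}
\begin{proof}
By Theorem~\ref{thm:equal}(3), the map becomes bijective after composition with $\av$. By the same theorem and Proposition~\ref{prop:ff}, $\av$ is bijective on these morphisms. The action of Frobenius follows from Lemma~\ref{lem:generate}, (C3), and $\Fr(N^\flat)=q^{-1}N^\flat$.
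\end{proof}

\subsection{Values of a central functor}
\begin{prop}\label{prop:objects}
Let $Y$ be a central functor to $\cH^\flat$. Then $Y(V)\cong\Z^\flat(V)$ as Weil sheaves, for every $V$.
\end{prop}
\begin{proof}
We may assume that $V=V_\lambda$. By Theorem~\ref{thm:equal}(4), both $\av Y(V)$ and $\av\Z^\flat(V)$ are tilting. By (C4), both have class $\sum_\mu\dim V(\mu)[\Delta^\IW_\mu]$. A tilting object is determined by its class, so they are isomorphic. By Theorem~\ref{thm:equal}(3), $Y(V)$ and $\Z^\flat(V)$ are then isomorphic in $\cP^\flat_\asph$. By Proposition~\ref{prop:ff}, the isomorphism and its inverse lift uniquely to $\cP^\flat$, and the lifts are mutually inverse.

Identify the two sheaves, and let $\varphi$ be the Weil structure of $\Z^\flat(V)$. That of $Y(V)$ is $u\varphi$, for a unit $u$ of $E=\End(\Z^\flat(V))$. Changing the identification by $g\in E^\times$ replaces $u$ with $gu\,\Fr(g)^{-1}$.

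By Corollary~\ref{cor:hom}, $E=\bigoplus_{d\geq0}E_d$ is a finite dimensional graded algebra with $E_0=\Qell$, and $\Fr=q^{-d}$ on $E_d$. Suppose that $u\equiv a(1+y)$ modulo $E_{>d}$, where $a\in\Qell^\times$, $y\in E_d$ and $d\geq1$. For $g=1-(1-q^{-d})^{-1}y$ we get $gu\,\Fr(g)^{-1}\equiv a$ modulo $E_{>d}$. After finitely many steps, $u=a$. Hence $Y(V)\cong\Z^\flat(V)^{(a)}$. Comparing the composition factors $\IC_{w_\lambda}$ by (C4) gives $a=1$.
\end{proof}

\section{Rigidity of central functors}\label{sec:rigid}
This section takes place in equal characteristic. We prove the following precise form of Theorem~\ref{intro:rigid}.

\begin{thrm}\label{thm:rigid}
Let $Y$ be a central functor to $\cH^\flat$. There are a bicharacter $c$ of $\Omega$ and a monoidal Weil isomorphism $T_c\circ Y\cong\Z^\flat$ which identifies the half-braidings against every $X\in\cP^\flat$. The isomorphism is unique up to the center of $\check G$. If $\Omega$ is cyclic, one can take $c=1$.
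\end{thrm}

By Corollary~\ref{cor:hom} and Proposition~\ref{prop:objects}, there are a linear monoidal functor $\theta:\Rep(\check G)\to\Rep(\check G)$ and a monoidal Weil isomorphism
\begin{equation}\label{eq:theta}
Y\cong\Z^\flat\circ\theta,
\end{equation}
and $\theta(V)\cong V$ for all $V$. In particular $\theta$ is an equivalence. We use \eqref{eq:theta} to identify its two sides. The point is to show that $\theta$ is symmetric after a twist, and we do so by comparing half-braidings.

Let $\tau$ and $\sigma$ be the half-braidings of $Y$ and $\Z^\flat$, and put
$$\gamma_{V,X}=\sigma_{\theta V,X}^{-1}\circ\tau_{V,X}\in\End(Y(V)\star X).$$
This is natural in $V$ and $X$, and it is a Weil morphism when $X$ is a Weil object.

\subsection{Half-braidings against simple objects}
\begin{lem}\label{lem:simple}
There is a bicharacter $b$ of $\Omega$ with the following property. If $V$ is irreducible with central character $\omega$ and $\IC_w\in\cH^\flat_{\omega'}$, then $\gamma_{V,\IC_w}$ is the scalar $b(\omega,\omega')$.
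\end{lem}
\begin{proof}
Since $\Delta_w$ is invertible, $\gamma_{V,\Delta_w}=u\star\id$ for a unique endomorphism $u$ of $Y(V)$, and $u$ is a Weil morphism. By Corollary~\ref{cor:hom}, $u$ is a scalar $b(V,w)$. Multiplicativity of half-braidings in $X$ gives $b(V,e)=1$, and $b(V,xy)=b(V,x)b(V,y)$ when the lengths add.

The functor $Y(V)\star(-)$ is exact on $\cP^\flat$. Applying it to $\delta\hookrightarrow\Delta_s$ and using naturality gives $b(V,s)=1$ for each simple reflection $s$. Hence $b(V,-)$ factors through a character of $\Omega$. Applying it to $\Delta_w\twoheadrightarrow\IC_w$ gives $\gamma_{V,\IC_w}=b(V,w)$.

Finally, fix $\omega'\in\Omega$. Multiplicativity in $V$ shows that $b(-,\omega')$ defines a tensor automorphism of the identity functor of $\Rep(\check G)$. Such an automorphism is given by a central element of $\check G$. So $b(V,\omega')$ depends only on the central character of $V$, and is multiplicative in it.
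\end{proof}

\subsection{Propagation through weights}
\begin{lem}\label{lem:weights}
Let $X',X''\in\cP^\flat$ be mixed, with $X'$ of weights $\leq i$ and $X''$ of weights $>i$. Then every Weil morphism $\Z^\flat(V)\star X''\to\Z^\flat(V)\star X'$ is zero.
\end{lem}
\begin{proof}
By duality, such a morphism corresponds to a Weil morphism
$$f:X''\to\Z^\flat(U)\star X',\qquad U=V^*\otimes V.$$
Since $\Z^\flat(U)\star(-)$ is exact, it suffices to show that all such $f$ vanish when $X'$ and $X''$ are simple. In that case $f$ lands in the kernel of $N^\flat_U\star\id$, by Theorem~\ref{thm:equal}(2). This kernel has weights $\leq i$, by Theorem~\ref{thm:equal}(1). So $f=0$.
\end{proof}

\begin{lem}\label{lem:lift}
Every $X\in\cP^\flat$ is a quotient of an object of $\cP^\flat$ which admits a mixed Weil structure.
\end{lem}
\begin{proof}
Let $K$ be a closed finite union of cells containing the support of $X$. The category of perverse sheaves on $K$ constructible along the cells has enough projectives \cite[\S\S3.2--3.3]{BGS}. The equivariant ones form a full subcategory $\cP_K$, closed under sums and subquotients. Taking largest equivariant quotients shows that $\cP_K$ has enough projectives too.

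It therefore suffices to treat the projective cover $P$ of $\IC_y$ in $\cP_K$. By uniqueness of projective covers, the Weil structure of $\IC_y$ lifts to $P$. Each composition factor $\IC_z^{(a)}$ in a radical layer of $P$ other than the top extends non-trivially with some factor $\IC_x^{(a')}$ of the previous layer. So $a'/a$ is an eigenvalue of Frobenius on $\Ext^1(\IC_x,\IC_z)$. These eigenvalues are $\ell$-adic units and Weil numbers \cite[\S5.1]{BBD}. By induction on the layer, $P$ is mixed.
\end{proof}

\begin{prop}\label{prop:braiding}
Let $V$ be irreducible with central character $\omega$, and let $X\in\cP^\flat\cap\cH^\flat_{\omega'}$. Then $\gamma_{V,X}=b(\omega,\omega')$.
\end{prop}
\begin{proof}
Put $\epsilon_X=\gamma_{V,X}-b(\omega,\omega')$. By naturality and exactness, the condition $\epsilon_X=0$ passes to quotients. By Lemma~\ref{lem:lift}, we may assume that $X$ is mixed.

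We argue by induction on the number of weights of $X$. If there is only one, then $X$ is semisimple and Lemma~\ref{lem:simple} applies. Otherwise let $X'$ be the lowest non-zero step of the weight filtration, and put $X''=X/X'$. By induction, $\epsilon_{X'}$ and $\epsilon_{X''}$ vanish. Hence $\epsilon_X$ factors through a Weil morphism $Y(V)\star X''\to Y(V)\star X'$. This is zero by Lemma~\ref{lem:weights}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Let $V,V'$ be irreducible, with central characters $\omega,\omega'$. Apply Proposition~\ref{prop:braiding} to $X=Y(V')$, and use (C2) for both $Y$ and $\Z^\flat$. Under the monoidal constraints of $\theta$, we obtain
\begin{equation}\label{eq:flip}
\theta(\mathrm{flip}_{V,V'})=b(\omega,\omega')\cdot\mathrm{flip}_{\theta V,\theta V'}.
\end{equation}
Take $V'=V$. Both flips are involutions, so $b(\omega,\omega)=\pm1$. The sign $-1$ would give $\theta(\Sym^2V)\cong\bigwedge^2\theta(V)$, which is impossible because $\theta$ preserves dimensions. Thus $b$ is alternating.

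Write $\Omega$ as a product of cyclic groups with generators $g_1,\dots,g_r$. Define a bicharacter $c$ by $c(g_i,g_j)=b(g_i,g_j)^{-1}$ for $i<j$, and $c(g_i,g_j)=1$ for $i\geq j$. Then
$$c(\omega,\omega')\,c(\omega',\omega)^{-1}=b(\omega,\omega')^{-1},$$
and $c=1$ if $r\leq1$. Replacing $Y$ by $T_c\circ Y$ multiplies $\tau_{V,X}$ by $c(\omega,\omega')c(\omega',\omega)^{-1}$. It does not change the underlying functor of $\theta$ or the maps $\sigma_{\theta V,X}$. After this replacement we have $b=1$.

Now $\theta$ is symmetric by \eqref{eq:flip}. By Tannaka duality it is isomorphic, as a monoidal functor, to pullback along an automorphism of $\check G$. This automorphism fixes every irreducible representation up to isomorphism, so it is inner. Therefore $\theta$ is monoidally isomorphic to the identity, and \eqref{eq:theta} gives a monoidal Weil isomorphism $Y\cong\Z^\flat$. It identifies the half-braidings by Proposition~\ref{prop:braiding} and the naturality of $\sigma$ in $V$.

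By Corollary~\ref{cor:hom}, two such isomorphisms differ by a tensor automorphism of the identity functor of $\Rep(\check G)$, that is, by a central element. \qed

\section{Monodromy of $p$-adic nearby cycles}\label{sec:monodromy}
Write the derived subalgebra of $\dg$ as a sum of simple ideals $\dg_{\mathrm{der}}=\bigoplus_i\dg_i$, and write $x=\sum_ix_i$ accordingly. Let $N_V^{\flat,i}$ be the endomorphism of $\Z^\flat(V)$ which corresponds to $x\mapsto(x_i)_V$ under Corollary~\ref{cor:hom}. Then $N^\flat=\sum_iN^{\flat,i}$.

\subsection{Constant terms}
We need two facts about the $p$-adic functor. Let $P\subset G$ be a standard parabolic subgroup with Levi factor $M$, and let $\Z_M$ be the central functor of $M$.
\begin{itemize}
\item[(a)] There is an additive constant term functor $\mathrm{CT}_P$, from $\cH$ to sheaves on the affine flag variety of $M$. Up to a shift on each connected component, there is an inertia-equivariant isomorphism $\mathrm{CT}_P\Z(V)\cong\Z_M(V|_{\check M})$. This combines the commutation of nearby cycles with constant terms \cite[\S6]{AGLR} and the compatibility of the Satake equivalence with constant terms \cite[Chapter VI]{FS}.
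\item[(b)] Suppose that $M$ has semisimple rank one. In the regular quotient, $\Z_M$ becomes restriction to the centralizer of a regular nilpotent element $n_0$ of the Lie algebra of $\check M$, and the monodromy becomes the action of $n_0$. This is the type $A_1$ case of \cite[Theorem 1.4]{ALWY}.
\end{itemize}

\begin{lem}\label{lem:nonzero}
For each $i$, the monodromy $N_{\dg_i}$ of $\Z(\dg_i)$ is non-zero.
\end{lem}
\begin{proof}
Choose a simple root of the $i$-th factor, and let $M$ be the corresponding Levi subgroup. The element $n_0$ of (b) is a non-zero element of $\dg_i$, so it acts non-trivially on $\dg_i$. Hence inertia acts non-trivially on $\Z_M(\dg_i|_{\check M})$. By (a), it acts non-trivially on $\Z(\dg_i)$. This action is unipotent with logarithm $N_{\dg_i}$.
\end{proof}

\subsection{Comparison with Gaitsgory's functor}
\begin{proof}[Proof of Theorem~\ref{intro:main}]
Apply Theorem~\ref{thm:rigid} to $Y=\Phi\circ\Z$. After twisting $\Phi$, it provides $\eta$ with properties (1) and (2), and it gives the uniqueness.

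Transport $N_V$ to an endomorphism $N'_V$ of $\Z^\flat(V)$. Since $\eta$ is a Weil morphism, $\Fr(N'_V)=q^{-1}N'_V$. By Corollary~\ref{cor:hom}, $N'_V$ lies in $M(V,V)_1$. As $\cO(\cN)_1=\dg_{\mathrm{der}}^*$, it is an equivariant linear map $\dg_{\mathrm{der}}\to\End(V)$.

Since $\eta$ is monoidal, for each $x\in\dg_{\mathrm{der}}$ the family $(N'_V(x))_V$ is a tensor derivation of the forgetful functor of $\Rep(\check G)$. So it is the action of a unique element $\xi(x)\in\dg$. The map $\xi:\dg_{\mathrm{der}}\to\dg$ is linear and equivariant. The $\dg_i$ are non-trivial, irreducible and pairwise non-isomorphic representations. By Schur's lemma,
\begin{equation}\label{eq:xi}
\xi(x)=\sum_ic_ix_i
\end{equation}
for some scalars $c_i$. Thus $N'=\sum_ic_iN^{\flat,i}$. For $V=\dg_i$ this reads $N'_V=c_iN^\flat_V$, so $c_i\neq0$ by Lemma~\ref{lem:nonzero}.
\end{proof}

\subsection{Weight and monodromy filtrations}
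\begin{thrm}\label{thm:wm}
Let $G$ be split over $F$. For all $V$ and $w$, the pair $(\Z(V)\star\IC_w,\,N_V\star\id)$ is mixed and monodromy-pure.
\end{thrm}
\begin{proof}
We may assume that $V$ is irreducible. The map of Beilinson-Drinfeld Grassmannians induced by $G\to G_{\mathrm{ad}}$ is ind-proper, so pushforward along it commutes with nearby cycles. On the generic fiber, it corresponds to restriction of representations. On the special fiber, it respects convolution and maps each connected component isomorphically onto a component. So we may assume that $G$ is adjoint.

Then $G$ is a product of simple groups. By the K\"unneth formula, $\Z(V)\star\IC_w$ is the external product of the corresponding sheaves for the factors, and its monodromy is the sum of theirs. External products preserve monodromy-purity \cite[1.6.9]{Del}. So we may assume that $G$ is simple.

By Theorem~\ref{intro:main}, $\Phi$ now carries our pair to the Weil sheaf $\Z^\flat(V)\star\IC_w$ with the endomorphism $c_1N^\flat_V\star\id$, where $c_1\neq0$. We conclude by Theorem~\ref{thm:equal}(1) and Lemma~\ref{lem:normalize}.
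\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:wm}]
The assertion is unaffected by a finite unramified extension of $F$. So we may assume that $G$ is split and that $\G$ is a standard parahoric. Let $\pi:\Fl\to\Fl_\G$ be the projection, let $w_\G$ be the longest element of the Weyl group of $\G$, and put $d=\ell(w_\G)$. Proper base change gives $\Z_\G(V_\mu)\cong\pi_*\Z(V_\mu)$. Hence
$$\pi^*\Z_\G(V_\mu)[d](d/2)\cong\Z(V_\mu)\star\IC_{w_\G},$$
compatibly with Frobenius and monodromy. The functor $\pi^*[d](d/2)$ is t-exact and conservative. It takes simple perverse sheaves to simple perverse sheaves of the same weight. So the claim follows from Theorem~\ref{thm:wm}.
\end{proof}

\section{Proof of the equivalence}\label{sec:proof}
We finish with Theorem~\ref{intro:ab}. The next two lemmas supply what was missing in types $G_2$, $F_4$ and $E_8$. The final argument is that of \cite{AB}.

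\begin{lem}\label{lem:tilting}
For every $V$, the $p$-adic sheaf $\av\Z(V)$ is tilting, and $\Delta^\IW_\mu$ occurs in it with multiplicity $\dim V(\mu)$.
\end{lem}
\begin{proof}
By Theorem~\ref{thm:equal}(3) and (4), the image of $\Z^\flat(V)$ in $\cP^\flat_\asph$ has a filtration by images of objects $\Delta_w$, and another by images of objects $\nabla_w$. The functor $\Phi$ induces an equivalence $\cP_\asph\cong\cP^\flat_\asph$ which preserves these objects. By Proposition~\ref{prop:objects}, the image of $\Z(V)$ in $\cP_\asph$ therefore has filtrations of the same kind. Now apply the exact functor $\cP_\asph\to\cP_\IW$ induced by $\av$. The multiplicities are given by (C4).
\end{proof}

\begin{lem}\label{lem:injective}
For all $V$ and $\lambda$, the $p$-adic functor $\cF_\IW$ is injective on $\Hom(\cO,V\otimes\cO(\lambda))$.
\end{lem}
\begin{proof}
First let $\lambda=0$. The map $\xi$ of \eqref{eq:xi} restricts to an equivariant automorphism of $\cN$, because the $c_i$ are non-zero. Consider the two monoidal functors $\Phi\circ\cF$ and $\cF^\flat\circ\xi^*$ on the objects $V\otimes\cO$, identified by $\eta$. They agree on morphisms of $\Rep(\check G)$, and by Theorem~\ref{intro:main}(3) they agree on tautological endomorphisms. By Lemma~\ref{lem:generate}, they agree on all morphisms.

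Corollary~\ref{cor:hom} now shows that $\cF(f)\neq0$ for every non-zero $f:\cO\to V\otimes\cO$. Since $\delta$ is simple, $\cF(f):\delta\to\Z(V)$ is a monomorphism. Since $\av$ is exact and $\av(\delta)\neq0$, we get $\cF_\IW(f)\neq0$.

For general $\lambda$, note that $\Spr\to\cN$ is proper and birational and that $\cN$ is affine. So $\cO(-\lambda)$ has a non-zero finite dimensional $\check G$-stable space $U$ of sections. Dualizing gives a non-zero map $\cO(\lambda)\to U^*\otimes\cO$, which is injective because $\Spr$ is integral. Composing with it reduces us to the case $\lambda=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:ab}]
The tilting property is Lemma~\ref{lem:tilting}. For $\lambda$ dominant and $n\in\mathbb{Z}$, consider the map
\begin{equation}\label{eq:final}
\Hom(\cO,V\otimes\cO(\lambda)[n])\rightarrow\Hom(\Delta^\IW_0,\av(J_\lambda\star\Z(V))[n])
\end{equation}
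induced by $\cF_\IW$. By duality, its target is $\Hom(\av\Z(V^*),\nabla^\IW_\lambda[n])$. By Lemma~\ref{lem:tilting}, this vanishes for $n\neq0$ and has dimension $\dim V^*(\lambda)$ for $n=0$. The same computation applies over $F^\flat$, where \eqref{eq:final} is bijective by Theorem~\ref{thm:equal}(3). So the source has these dimensions as well. By Lemma~\ref{lem:injective}, the $p$-adic map \eqref{eq:final} is bijective.

The triangulated category $D^{\mathrm b}\Coh^{\check G}(\Spr)$ is generated by the $V\otimes\cO(\lambda)$ with $\lambda$ dominant. It is also generated by the $\cO(\mu)$ with $\mu\in X_*(T)$; see \cite[Lemma 6.2.8]{AR} for both statements. The first shows that $\cF_\IW$ is bijective on all morphisms out of $\cO$. Twisting by $\cO(\mu)$ corresponds to convolution with the invertible object $J_\mu$, so the same holds for morphisms out of $\cO(\mu)$. The second statement then shows that $\cF_\IW$ is fully faithful.

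Its essential image is thus a triangulated subcategory, and it contains every $\av(J_\mu)$. This perverse sheaf has the same class as $\Delta^\IW_\mu$. So it contains the simple object indexed by $\mu$ exactly once, and its other composition factors have smaller support. By induction on the support, the image contains all simple objects. Hence it is all of $D_\IW$.
\end{proof}

\end{document}
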